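\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\DeclareMathOperator{\Tr}{Tr}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\Sch}{\mathbf{S}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
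\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{corollary}[theorem]{\bf Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\newtheorem{example}[theorem]{\bf Example}

\begin{document}

\title[Periodic operators on hyperbolic groups]{Absence of singular continuous spectrum for periodic operators on hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a self-adjoint periodic operator with an exponentially decaying kernel on a non-elementary hyperbolic group has no singular continuous spectrum. This covers all Cayley graphs of such groups, and the Laplacian on the universal cover of any closed manifold of negative curvature. The proof treats the resolvent as the Cauchy transform of a Hilbert space valued measure and turns its singular boundary values into factorisations of the operator.
\end{abstract}

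\maketitle

\section{Introduction}\label{sec.a}

\subsection{The spectral type of periodic operators}

Let $\Gamma$ be a finitely generated group and let $\calN$ be a separable Hilbert space. By a \emph{periodic operator} we mean a bounded self-adjoint operator in $\ell^2(\Gamma,\calN)$ of the form
\begin{equation}
(H\psi)(x)=\sum_{g\in\Gamma}h(g)\psi(g^{-1}x).
\label{a1}
\end{equation}
A basic question about such an operator is whether it can have singular continuous spectrum. We consider exponentially decaying kernels: for some $\gamma>0$,
\begin{equation}
\sum_{g\in\Gamma}e^{\gamma\operatorname{len}(g)}\norm{h(g)}_{\Sch_2}^2<\infty .
\label{a2}
\end{equation}
Here $\operatorname{len}$ is the word length and $\Sch_p$ denotes the Schatten class. There are two main examples.

\begin{example}\label{exa.a1}
Let $\Gamma$ act on a locally finite graph with finite vertex stabilisers and $n<\infty$ vertex orbits. The $\ell^2$ space of the graph embeds equivariantly into $\ell^2(\Gamma,\bbC^n)$. After extension by zero, the adjacency operator, or any invariant self-adjoint operator of finite range, takes the form \eqref{a1} with a finitely supported $h$.
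\end{example}

\begin{example}\label{exa.a2}
Let $\wt M$ be a normal cover, with deck group $\Gamma$, of a closed Riemannian manifold. Let $V$ be a bounded real $\Gamma$-invariant function on $\wt M$, and let $\calN$ be the $L^2$ space of a bounded fundamental domain. Then $H=\exp(\Delta-V)$ has the form \eqref{a1}. Condition \eqref{a2} follows from the Gaussian upper bound for the heat kernel \cite{CLY} and the Feynman--Kac formula.
\end{example}

The answer is classical for two families of groups.

\begin{theorem}[see \cite{Kuchment} and \cite{Aomoto,Sauer,ABS}]\label{thm.a0}
If $\Gamma$ is virtually abelian or virtually free, then the operators of Example~\ref{exa.a1} have no singular continuous spectrum.
\end{theorem}

The first case rests on Floquet theory, and the second on the algebraicity of the Green function. Some hypothesis on the group is needed, since the lamplighter group has a Cayley graph with purely singular continuous spectrum \cite{GP}.

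For a general Gromov hyperbolic group neither argument is available. Keller, Lenz and Warzel \cite{KLW} drew attention to the fact that the spectral type was unknown even for the regular tilings of the hyperbolic plane. The closest results known to us are the following.
\begin{itemize}
\item Bordenave \cite{Bordenave} proved logarithmic regularity of spectral measures for a class of groups which includes surface groups.
\item Nachmias \cite{Nachmias} showed that regular hyperbolic tilings have no $\ell^2$ eigenfunctions.
\item Becker and Oltman \cite{BO} obtained absolutely continuous (a.c.) spectrum on a set of energies of positive measure for weakly disordered operators on the $\{4,5\}$ tiling.
\item The preprint \cite{Atiyah} establishes the strong Atiyah conjecture for torsion-free subgroups of hyperbolic groups. This controls the point spectrum.
\item Ballmann, Mukherjee and Polymerakis \cite{BMP} proved absolute continuity of the Laplacian for two special classes of Hadamard manifolds.
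\end{itemize}

\subsection{Main results}

Our main result settles the question for all non-elementary hyperbolic groups and at all energies.

\begin{theorem}\label{thm.a1}
Let $\Gamma$ be a non-elementary hyperbolic group, and let $H$ be a periodic operator satisfying \eqref{a2}. Then there is a closed, at most countable set $Z\subset\bbR$ such that the spectrum of $H$ on $\bbR\setminus Z$ is purely a.c. In particular, $H$ has no singular continuous spectrum. If $\dim\calN<\infty$, then $Z$ can be chosen so that the density of states is locally bounded on $\bbR\setminus Z$.
\end{theorem}

For torsion-free groups one can say more.

\begin{corollary}\label{cr.a2}
Let $\Gamma$ be a torsion-free non-elementary hyperbolic group and let $\calN=\bbC$. Then every periodic operator satisfying \eqref{a2} is either a multiple of the identity or has purely a.c. spectrum. In particular, every Cayley graph of $\Gamma$ has purely a.c. spectrum.
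\end{corollary}

\begin{corollary}\label{cr.a3}
Let $\wt M$ be the universal cover of a closed Riemannian manifold of negative sectional curvature, and let $V$ be a bounded real periodic potential. Then $-\Delta+V$ has no singular continuous spectrum in $L^2(\wt M)$, and its eigenvalues, if there are any, have no finite accumulation point.
\end{corollary}

\begin{remark}
Condition \eqref{a2} cannot be relaxed to decay faster than every power. Indeed, $\Gamma$ contains an infinite cyclic subgroup, and there are $C^\infty$ functions on the circle whose distribution has a singular continuous part. We do not prove that $Z$ is finite in Example~\ref{exa.a1}, and we do not exclude eigenvalues in Corollary~\ref{cr.a3}.
\end{remark}

\subsection{Method of proof}

We start from an idea of Pushnitski and Volberg \cite{PV}. They showed that the trace class hypothesis of scattering theory can be replaced by a bound
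\begin{equation}
\norm{GE(\delta)G^*}_{\Sch_p}\leq\nu(\delta),
\label{a3}
\end{equation}
where $E$ is the spectral measure and $\nu$ is a scalar measure. The sandwiched resolvent is then the Cauchy transform of a Banach space valued measure of finite variation, and its boundary behaviour is controlled by $\nu$.

We meet a similar failure of the trace class. On a free group, a finite range operator commutes with the indicator of a half-tree up to finite rank. On a hyperbolic group the natural commutators $[f,H]$ lie in $\Sch_p$ only for large $p$. However, Haagerup's inequality gives a bound of the type \eqref{a3}, in which $\nu$ is the density of states; see \eqref{d3}. In \cite{PV} such a bound is used at almost every energy. We use it at the exceptional energies, and we need only the imaginary part of the Cauchy transform.

Assume for this discussion that $\dim\calN<\infty$. Call $\lambda\in\bbR$ a \emph{threshold} if the Poisson integral of $\nu$ is unbounded near $\lambda$. At a threshold, the normalised imaginary part of the resolvent has a non-zero limit point $\varphi$, and
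\begin{equation}
\varphi(H-\lambda)=0,\qquad \varphi[f,H]\varphi=0
\label{a4}
\end{equation}
for all cut-off functions $f$. In Section~\ref{sec.d} we show that if $\lambda$ is not an eigenvalue, then \eqref{a4} forces a factorisation
\begin{equation}
H-\lambda=lb,\qquad \varphi l=0,\quad b\varphi=0,
\label{a5}
\end{equation}
with exponentially decaying $l$ and $b$. The tool is a division theorem for exponentially decaying kernels. It is proved in Section~\ref{sec.c} and is the main technical step. In Section~\ref{sec.e} we show that factorisations, taken up to the obvious equivalence, locally form a finite dimensional analytic set. By \eqref{a5}, a threshold is a critical value of the holomorphic function $\lambda$ on this set, and there are only countably many such values.

Several ingredients are borrowed.
\begin{itemize}
\item For trace class commutators, the second relation in \eqref{a4} is a familiar property of singular spectrum, cf. \cite{Voiculescu}.
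\item The use of commutators to study kernels of convolution operators goes back to Linnell \cite{Linnell}; see also \cite{MSY}.
\item Haagerup's inequality and cut-off functions like ours also appear in \cite{Atiyah}, and Section~\ref{sec.c} may overlap with that work. Our proofs do not rely on it, and we claim no priority for the statements about eigenvalues.
\item We use the extremal problem of Kiefer and Wolfowitz \cite{KW}, Widman's hole filling \cite{Widman}, the Akemann--Ostrand phenomenon \cite{AO}, and Kuranishi's reduction to finite dimensions \cite{Kuranishi}.
\end{itemize}

\section{Commutator estimates on hyperbolic groups}\label{sec.b}

\subsection{Definitions and background}

From now on $\Gamma$ is a non-elementary hyperbolic group with identity element $o$. Given a metric $d$ on $\Gamma$, we write
$$
\abs{x}=d(o,x),\qquad (x|x')_y=\tfrac12\bigl(d(x,y)+d(x',y)-d(x,x')\bigr).
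$$

\begin{proposition}\label{prp.b1}
There exist a left invariant metric $d$ on $\Gamma$, quasi-isometric to the word metric, and positive integers $K$, $s$ with the following properties.
\begin{enumerate}[\rm (i)]
\item $e^{-(x|x'')_y}\leq e^{-(x|x')_y}+e^{-(x'|x'')_y}$ for all $x,x',x'',y$.
\item If $0\leq r\leq\abs{x}$, there is $y$ with $\abs{\abs{y}-r}\leq K$ and $(o|x)_y\leq K$.
\item $\norm{u*v}_{\ell^2}+\norm{v*u}_{\ell^2}\leq C\norm{(1+\abs{\cdot})^su}_{\ell^2}\norm{v}_{\ell^2}$ for all $u,v:\Gamma\to\bbC$.
\end{enumerate}
\end{proposition}

One can take a small multiple of the Green metric; see \cite{NS} for (i) and \cite{BHM} for (ii). Part (iii) is Haagerup's inequality \cite{Haagerup,dlH,Jolissaint}. We fix this metric and put $\rho(x,x')=e^{-(x|x')_o}$. By (i), $\rho$ satisfies the triangle inequality.

We work with matrix valued functions on $\Gamma$, and we allow infinite matrices. The Hilbert--Schmidt norm of $u(x)$ is denoted by $\abs{u(x)}$. For $t>0$ we set $w_t(r)=e^{tr}(1+tr)^s$ and
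$$
\norm{u}^2=\sum_x\abs{u(x)}^2,\qquad
\norm{u}_{\pm t,y}^2=\sum_x w_t(d(x,y))^{\pm2}\abs{u(x)}^2 .
$$
We omit $y$ if $y=o$, and we put $\norm{u}_0=\norm{u}$. For real $r$, let $\calA_r$ be the Hilbert space of scalar functions with $\norm{u}_r<\infty$. The embedding $\calA_r\subset\calA_{r'}$ is compact if $r'<r$.

Convolution is written as $uv$. Proposition~\ref{prp.b1}(iii), applied to $\abs{u(\cdot)}$ and $\abs{v(\cdot)}$ with weights, and duality give
\begin{equation}
\norm{uv}_r\leq C\norm{u}_t\norm{v}_r,\quad \norm{vu}_r\leq C\norm{u}_t\norm{v}_r,
\qquad t>0,\ \abs{r}\leq t.
\label{b1}
\end{equation}
Thus $\calA_t$, $t>0$, is a Banach algebra up to an equivalent norm. Also, the norm of convolution by $u$ in $\ell^2$ satisfies $\norm{u}_{\op}\leq C_t\norm{u}_t$. We put
$$
\calO=\bigcup_{t>0}\calA_t,\qquad u^*(x)=u(x^{-1})^*,\qquad \tau(u)=\Tr u(o),
$$
and we identify convolution operators with their kernels. The density of states measure of $H$ is $\tau(E(\cdot))$. Unless stated otherwise, the elements of $\calA_t^n$, $\calO^n$ and $\ell^2$ are \emph{rows}, on which matrices act from the right. This action commutes with left translations.

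The letters $f$ and $\phi$ are reserved for scalar functions acting by \emph{pointwise} multiplication. We define the commutator
\begin{gather*}
[u,b]_f=(fu)b-f(ub),\\
[u,b]_f(x')=\sum_x\bigl(f(x)-f(x')\bigr)u(x)b(x^{-1}x').
\end{gather*}

\subsection{Shadows and cut-off functions}

For an integer $m\geq0$ and for $A>0$, define the shells and the shadows
$$
\Sigma_m=\{y:\abs{\abs{y}-m}\leq K\},\qquad U_A(y)=\{x:(o|x)_y\leq A\}.
$$
Since $(o|x)_y=\abs{y}-(x|y)_o$, for $x\in U_A(y)$ we have
\begin{equation}
\abs{x}\geq(x|y)_o\geq\abs{y}-A,\qquad d(x,y)\leq\abs{x}-\abs{y}+2A.
\label{b2}
\end{equation}
If $y,y'\in\Sigma_m$ and their shadows meet, then \eqref{b2} and Proposition~\ref{prp.b1}(i) give $d(y,y')\leq4K+2A+2$. Hence the shadows $U_A(y)$, $y\in\Sigma_m$, have \emph{bounded overlap}, uniformly in $m$. Proposition~\ref{prp.b1}(ii) and \eqref{b2} also show that
\begin{equation}
\min_{\omega\in\Sigma_R}\rho(x,\omega)\leq e^{2K-R}\quad\text{ if }\abs{x}\geq R.
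\label{b3}
\end{equation}

A function $f:\Gamma\to[0,1]$ is a \emph{cut-off at $y$ with constant $A$} if
$$
\abs{f(x)-f(x')}\leq Ae^{-(x|x')_y},\qquad x,x'\in\Gamma.
$$
It is then a cut-off at any other point $y'$, with constant $Ae^{d(y,y')}$. When the constant is irrelevant we simply say ``cut-off''. By Proposition~\ref{prp.b1}(i), the function $x\mapsto\Theta(e^{-(\omega|x)_y})$ is a cut-off at $y$ for any $\omega\in\Gamma$ and any Lipschitz $\Theta:[0,1]\to[0,1]$.

We need a partition of unity. Take $\Theta$ equal to $0$ on $[0,e^{-K-1}]$ and to $1$ on $[e^{-K},1]$, and let $\wt f_y(x)=\Theta(e^{-(o|x)_y})$. Fix $m$, order $\Sigma_m$ arbitrarily, and put
$$
f_y=\wt f_y\prod_{y'<y}(1-\wt f_{y'}),\qquad y\in\Sigma_m .
$$
Only the $y'$ within a bounded distance of $y$ affect this product. So, with $A$ independent of $m$ and $y$,
\begin{equation}
\text{$f_y$ is a cut-off at $y$ with constant $A$, supported in $U_A(y)$.}
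\label{b4}
\end{equation}
By Proposition~\ref{prp.b1}(ii),
\begin{equation}
\sum_{y\in\Sigma_m}f_y(x)=1\quad\text{ if }\abs{x}\geq m.
\label{b5}
\end{equation}

In the next lemma $\abs{u(x)}$ may be understood as the operator norm of $u(x)$.

\begin{lemma}\label{lma.b2}
Let $0<t\leq1/2$ and $\norm{b}_t<\infty$.
\begin{enumerate}[\rm (i)]
\item For any cut-off $f$, one has $\norm{[u,b]_f}_t\leq C_f\norm{b}_t\norm{u}_{-t/2}$.
\item For any family $f_y$, $y\in\Sigma_m$, satisfying \eqref{b4},
$$
\sum_{y\in\Sigma_m}\norm{[u,b]_{f_y}}_{t,y}^2\leq C\norm{b}_t^2\sum_xe^{-t\abs{\abs{x}-m}}\abs{u(x)}^2,
$$
where $C$ depends only on $\Gamma$, $t$ and $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. A cut-off at $y$ satisfies $\abs{f(x)-f(x')}\leq Ce^{-2t(x|x')_y}$. Therefore
\begin{equation}
w_t(d(y,x'))\abs{f(x)-f(x')}\leq C(1+d(y,x))^se^{-td(y,x)}w_t(d(x,x')).
\label{b6}
\end{equation}
Put $\wt b(g)=w_t(\abs{g})\abs{b(g)}$, so that $\norm{\wt b}=\norm{b}_t$. Part (i) follows from \eqref{b6} with $y=o$ and Haagerup's inequality, with the polynomial weight placed on the factor containing $u$.

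2. For an integer $j\geq0$, let $T_{y,j}(x')$ be the sum of $\abs{u(x)}\wt b(x^{-1}x')$ over those $x$ for which $j\leq d(x,y)<j+1$ and at least one of $x$, $x'$ lies in $U_A(y)$. We claim that
\begin{equation}
\sum_{y\in\Sigma_m}\norm{T_{y,j}}^2\leq C(1+j)^{2s}\norm{b}_t^2\sum_{\abs{\abs{x}-m}\leq j+K+1}\abs{u(x)}^2.
\label{b7}
\end{equation}
Let $m'=\max(m-j-K,0)$. For each $y\in\Sigma_m$ choose $z(y)\in\Sigma_{m'}$ with $y\in U_K(z(y))$. Suppose that $d(x,y)<j+1$ and $z=z(y)$. Then $(x|y)_o\geq\abs{z}-K-1$, so \eqref{b2} and Proposition~\ref{prp.b1}(i) give
\begin{equation}
x\in U_{K+2}(z),\qquad d(x,z)\leq2j+C,\qquad \abs{\abs{x}-m}\leq j+K+1.
\label{b8}
\end{equation}
Let $u_z$ be the restriction of $\abs{u(\cdot)}$ to the set \eqref{b8}. By bounded overlap, each pair $(x,x')$ contributes to $T_{y,j}$ for boundedly many $y$. Minkowski's inequality in $y$ therefore yields
$$
\Bigl(\sum_{y:\,z(y)=z}T_{y,j}(x')^2\Bigr)^{1/2}\leq C(u_z\wt b)(x').
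$$
The function $u_z$ is supported in a ball of radius $2j+C$. Hence $\norm{u_z\wt b}\leq C(1+j)^s\norm{u_z}\norm{\wt b}$ by Haagerup's inequality. Squaring, summing over $z$ and using bounded overlap again, we obtain \eqref{b7}.

3. By \eqref{b6}, the square root of the left side in (ii) is at most
$$
C\sum_{j\geq0}(1+j)^se^{-tj}\Bigl(\sum_y\norm{T_{y,j}}^2\Bigr)^{1/2}.
$$
The last sum in \eqref{b7} is at most $Ce^{tj}\sum_xe^{-t\abs{\abs{x}-m}}\abs{u(x)}^2$. So the series in $j$ converges, and (ii) follows.
\end{proof}

\section{Division of exponentially decaying kernels}\label{sec.c}

\subsection{The division theorem}

Consider finitely supported self-adjoint finite matrices $\xi$ with entries in $\bbQ+i\bbQ$ whose spectrum does not contain $1/2$. Let $\calQ$ be the countable set of their spectral projections corresponding to $(1/2,\infty)$.

Each $q\in\calQ$ is a matrix over $\calO$, by the usual Combes--Thomas argument. Namely, conjugation by the multiplier $e^{t\min(\abs{x},M)}$ changes $\xi$ by $O(t)$ in operator norm, uniformly in $M$. So the conjugated resolvents remain bounded on a suitable contour when $t$ is small.

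\begin{theorem}\label{thm.c1}
Let $0<\sigma\leq1/2$, and let $I_0\subset\calA_\sigma^n$ be any set of rows. Then there exist $t_0\in(0,\sigma]$, a $k\times k$ projection $q\in\calQ$ and a $k\times n$ matrix $b=qb$, both with entries in $\calA_{t_0}$, such that:
\begin{enumerate}[\rm (i)]
\item $I_0\subset\calA_{t_0}^kb$, and the rows of $b$ lie in the $\calO$-module generated by $I_0$;
\item if $u=uq\in\ell^2$ and $ub=0$, then $u=0$;
\item for every $t\in(0,t_0]$ one has $\norm{u}_t\leq C_t\norm{ub}_t$ for all $u=uq\in\calA_t^k$.
\end{enumerate}
\end{theorem}

In this section a \emph{module} is a closed left $\calA_\sigma$-submodule $I\subset\calA_\sigma^n$. A \emph{system in $I$} is a matrix $B$ with countably many rows $B_i\in I$ such that $\norm{B}_\sigma^2=\sum_i\norm{B_i}_\sigma^2<\infty$.

A system is \emph{complete} if every $c\in I$ equals $vB$ for some row $v\in\ell^2$. A module $I$ is \emph{saturated} if $vB\in I$ whenever $B$ is a system in $I$, $v\in\ell^2$ and $vB\in\calA_\sigma^n$.

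\begin{lemma}\label{lma.c2}
Every module contains a complete system.
\end{lemma}

\begin{proof}
1. Let $\calK$ be the set of $n\times n$ matrices $B^*B$, where $B$ is a system in $I$ with $\norm{B}_\sigma\leq1$. The matrix $B^*B$ is an affine function $F(S)$ of the operator $S=\sum_i\langle\cdot,B_i\rangle B_i$ in the Hilbert space $I$. Here $S$ runs over the weak-$*$ compact convex set $\{S\geq0:\Tr S\leq1\}$.

Let $\Pi_j$ be finite rank projections in $I$ increasing to the identity. The embedding $I\subset\calA_{\sigma/2}^n$ is compact, and $\norm{B}_{\op}\leq C\norm{B}_{\sigma/2}$. Hence $F(\Pi_jS\Pi_j)\to F(S)$ in operator norm, uniformly in $S$. Thus $F$ is continuous, and $\calK$ is convex and compact in operator norm.

2. For $\eps>0$, let $F_\eps$ maximise $\tau(\log(F+\eps))$ over $F\in\calK$. Let $c\in I$ with $\norm{c}_\sigma\leq1$. Differentiating along the segment from $F_\eps$ to $c^*c$, we get
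$$
\tau\bigl(c(F_\eps+\eps)^{-1}c^*\bigr)\leq\tau\bigl(F_\eps(F_\eps+\eps)^{-1}\bigr)\leq n.
$$
Let $F=B^*B$ be a limit point of $F_\eps$ as $\eps\to0$. Then $\tau(c(F+\delta)^{-1}c^*)\leq n$ for all $\delta>0$. The rows $v_\delta=c(F+\delta)^{-1}B^*$ satisfy
$$
\norm{v_\delta}^2\leq n,\qquad \norm{c-v_\delta B}^2=\delta^2\norm{c(F+\delta)^{-1}}^2\leq n\delta .
$$
A weak limit point $v$ of $v_\delta$ as $\delta\to0$ solves $vB=c$.
\end{proof}

\subsection{Saturated modules}

Let $I$ be a saturated module, and let $B$ be any complete system in $I$. Denote by $Q$ the orthogonal projection onto $\{v\in\ell^2:vB=0\}$, and put $P=1-Q$. Both projections are convolution operators acting from the right.

Each $c\in I$ equals $vB$ for a unique $v=vP$, and $v$ depends continuously on $c$ by the closed graph theorem. Since $I$ is saturated, it follows that
\begin{equation}
\norm{vP}\leq C\norm{vB}_\sigma\quad\text{ for all }v\in\ell^2.
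\label{c1}
\end{equation}
Here and below the right side is allowed to be infinite. Applying \eqref{c1} to the rows of the identity matrix, we see that $\norm{P}\leq C\norm{B}_\sigma<\infty$.

\begin{lemma}\label{lma.c3}
The projection $P$ is a limit, in operator norm, of finitely supported finite matrices.
\end{lemma}

\begin{proof}
Put $T(N)=\sum_{\abs{g}\geq N}\abs{P(g)}^2$. By Haagerup's inequality, it suffices to show that $T(N)$ decays faster than every power of $N$.

1. Let $f$ be a cut-off. Put $Q_x=Q(x^{-1}\,\cdot\,)$ and $W(x,x')=((fQ_x)P)(x')$. Since $Q_xB=0$, we have $(fQ_x)B=[Q_x,B]_f$. Applying \eqref{c1} to each row gives
\begin{equation}
\sum_{x'}\abs{W(x,x')}^2\leq C\norm{[Q_x,B]_f}_\sigma^2 .
\label{c2}
\end{equation}
The operator identity $Pf-fP=PfQ-QfP$ reads
\begin{equation}
\bigl(f(x')-f(x)\bigr)P(x^{-1}x')=W(x',x)^*-W(x,x').
\label{c3}
\end{equation}

2. Let $r=e^{-K}/5$. For $\omega\in\Gamma$ put
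$$
E_\omega=\{x:\rho(x,\omega)\leq r\},\qquad F_\omega=\{x:\rho(x,\omega)\geq4r\}.
$$
Choose a cut-off $f$ which equals $0$ where $\rho(\cdot,\omega)\leq2r$ and equals $1$ where $\rho(\cdot,\omega)\geq3r$.

If $x\in E_\omega$, then $\rho(x,\cdot)\geq r$ on the support of $f$. Hence the left translate of $f$ by $y=x^{-1}$ satisfies \eqref{b4}, with $A$ independent of $x$. The same translation takes $Q_x$ to $Q$. For $x\in F_\omega$ we argue in the same way with $1-f$, which only changes the sign of the commutator. Lemma~\ref{lma.b2}(ii) now gives
$$
\sum_{x\in(E_\omega\cup F_\omega)\cap\Sigma_m}\norm{[Q_x,B]_f}_\sigma^2
\leq Ce^{-\sigma m}+C\sum_ge^{-\sigma\abs{\abs{g}-m}}\abs{P(g)}^2 .
$$
We sum this over $m\geq N-K$ and use \eqref{c2} and \eqref{c3}. The result is
\begin{equation}
\sum_{\substack{x\in E_\omega,\ x'\in F_\omega\\ \abs{x},\abs{x'}\geq N}}\abs{P(x^{-1}x')}^2
\leq C_\omega\bigl(T(N/2)+e^{-\sigma N/2}\bigr).
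\label{c4}
\end{equation}

3. Fix $R$ with $e^{2K-R}\leq r$. Let $N$ be large and let $\abs{g}\geq4N$. By Proposition~\ref{prp.b1}(ii), there are at least $N/C$ points $y$ with $N\leq\abs{y}\leq2N$ and $(o|g)_y\leq K$. For each of them, $x=y^{-1}$ and $x'=y^{-1}g$ satisfy
$$
x^{-1}x'=g,\qquad \abs{x},\abs{x'}\geq N,\qquad \rho(x,x')\geq5r.
$$
By \eqref{b3}, $(x,x')\in E_\omega\times F_\omega$ for some $\omega\in\Sigma_R$. Summing \eqref{c4} over the finite set $\Sigma_R$, we get
$$
T(4N)\leq\frac CN\bigl(T(N/2)+e^{-\sigma N/2}\bigr).
$$
As $T$ is bounded, induction gives $T(N)=O(N^{-j})$ for every $j$.
\end{proof}

\begin{lemma}\label{lma.c4}
Let $B$ be a complete system in a saturated module $I$. Then Theorem~\ref{thm.c1} holds for $I_0=I$ with $b=qB'$, where $B'$ consists of the first $k$ rows of $B$. Moreover, the map $D:I\to\calA_{t_0}^kq$ defined by $(Dc)b=c$ is bounded.
\end{lemma}

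\begin{proof}
1. By Lemma~\ref{lma.c3}, there is a $k\times k$ projection $q\in\calQ$ which, extended by zero, satisfies $\norm{P-q}_{\op}<1/2$. Fix $\sigma_1\in(0,\sigma]$ with $\norm{q}_{\sigma_1}<\infty$. From \eqref{c1} we get
\begin{equation}
\norm{v}\leq C_1\bigl(\norm{vB'}_\sigma+\norm{v(1-q)}\bigr)
\label{c5}
\end{equation}
for all rows $v\in\ell^2$ of length $k$. This proves (ii).

The map $u\mapsto uP$ takes $\ell^2q$ onto $\ell^2P$. Hence each $c\in I$ equals $uB'=ub$ for a unique $u=uq\in\ell^2$, and $\norm{u}\leq C_1\norm{c}_\sigma$.

Let $f_y$ be the partition of unity \eqref{b5}. For any $u=uq\in\ell^2$ we have
\begin{equation}
(f_yu)B'=f_y(ub)+[u,B']_{f_y},\qquad (f_yu)(1-q)=-[u,q]_{f_y}.
\label{c6}
\end{equation}
Put $\calE_m=\sum_xe^{-\sigma_1\abs{\abs{x}-m}}\abs{u(x)}^2$. Lemma~\ref{lma.b2}(ii) gives
\begin{equation}
\sum_{y\in\Sigma_m}\Bigl(\norm{[u,B']_{f_y}}_{\sigma,y}^2+\norm{[u,q]_{f_y}}^2\Bigr)\leq C\calE_m.
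\label{c7}
\end{equation}
In the rest of the proof, $C$ and $C_0$ do not depend on $m$, $t$, $M$, $L$ or $\eps$.

2. Let us show that $u$ decays if $ub=c\in I$. We apply \eqref{c5}, translated to the point $y$, to $v=f_yu$, and sum the squares over $y\in\Sigma_m$. By \eqref{b2} and bounded overlap, $\sum_y\norm{f_yc}_{\sigma,y}^2\leq Ce^{-2\sigma m}\norm{c}_\sigma^2$. So \eqref{b5}, \eqref{c6} and \eqref{c7} give
$$
\sum_{\abs{x}\geq m}\abs{u(x)}^2\leq C\calE_m+Ce^{-2\sigma m}\norm{c}_\sigma^2 .
$$
Let $t\leq\sigma_1/4$ and put $J=\sum_xe^{2t\min(\abs{x},M)}\abs{u(x)}^2$. Multiplying by $e^{2tm}$ and summing over $0\leq m\leq M$, we obtain
$$
\frac{J-\norm{u}^2}{e^{2t}-1}\leq CJ+C\norm{c}_\sigma^2 .
$$
For small $t$ the term $CJ$ is absorbed by the left side. Letting $M\to\infty$, we see that $D:I\to\calA_{t_0}^kq$ is bounded for small $t_0$. This proves (i).

3. We claim that for any $L,\eps>0$ there is $C'$ such that
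\begin{multline}
\norm{1_{\{\abs{x}\leq L\}}v}\leq2C_1\bigl(\norm{c}_\sigma+\norm{v(1-q)}\bigr)\\
+\eps\norm{v}+C'\norm{vB'-c}
\label{c8}
\end{multline}
for all $v\in\ell^2$ and $c\in\calA_\sigma^n$. Suppose not. Then there are $v_j$, $c_j$ which violate \eqref{c8} with $C'=j$ and for which the left side equals $1$. These sequences are bounded, so along a subsequence they have weak limits $v$ and $c$. The limits satisfy
$$
vB'=c,\qquad 2C_1\bigl(\norm{c}_\sigma+\norm{v(1-q)}\bigr)\leq1,\qquad \norm{v}\geq1;
$$
the last inequality holds because balls are finite. This contradicts \eqref{c5}.

4. Let $u=uq\in\calA_t^k$. We apply \eqref{c8}, translated to $y$, with $v=f_yu$ and $c=[u,B']_{f_y}$. Summing the squares over $y\in\Sigma_m$ and using \eqref{b2}, \eqref{c6} and \eqref{c7}, we get
\begin{multline*}
\sum_{m\leq\abs{x}\leq m+L-C_0}\abs{u(x)}^2\\
\leq C\calE_m+\sum_{\abs{x}\geq m-C_0}\bigl(C\eps^2\abs{u(x)}^2+C''\abs{(ub)(x)}^2\bigr),
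\end{multline*}
where $C''$ depends on $L$ and $\eps$. Suppose that $L\geq2C_0+2$ and $t\leq\min(1/L,\sigma_1/(4s+4))$. We multiply by $w_t(m)^2$ and sum over $m\geq0$. Since $t\leq(\log w_t)'\leq(s+1)t$, this gives
$$
L\norm{1_{\{\abs{x}>L\}}u}_t^2\leq C(1+\eps^2/t)\norm{u}_t^2+CC''t^{-1}\norm{ub}_t^2 .
$$
Fix $L\geq4C$, and for each admissible $t$ take $\eps^2=t$. Then
$$
\norm{u}_t\leq C_t\bigl(\norm{ub}_t+\norm{1_{\{\abs{x}\leq L\}}u}\bigr).
$$
The last term is given by a finite rank operator, so $u\mapsto ub$ has closed range on $\calA_t^kq$. This map is injective by (ii), and (iii) follows.
\end{proof}

\subsection{General sets of rows}

\begin{proof}[Proof of Theorem~\ref{thm.c1}]
1. Let $M$ be a maximal proper $\calO$-submodule of $\calO^k$. Denote by $\widehat M$ the set of rows in $\calO^k$ of the form $vG$, where $v\in\ell^2$, the rows of $G$ lie in $M$, and $\norm{G}_t<\infty$ for some $t>0$. This is an $\calO$-module containing $M$. We claim that $\widehat M=M$.

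If not, then $\widehat M=\calO^k$. Stacking the matrices $G$ which correspond to the $k$ rows of the identity, we obtain a complete system in $\calA_t^k$, for some $t\leq1/2$, with rows in $M$. The module $\calA_t^k$ is trivially saturated. By Lemma~\ref{lma.c4}, the rows of the identity are $\calO$-combinations of finitely many rows of this system. So $M=\calO^k$, a contradiction.

In particular, $M\cap\calA_t^k$ is closed in $\calA_t^k$. Indeed, a point of its closure is a sum $\sum_jc_j$ with $c_j\in M$ and $\sum_j\norm{c_j}_t<\infty$. Taking $G_j=\norm{c_j}_t^{-1/2}c_j$ for the non-zero terms, we see that this sum lies in $\widehat M$.

2. An intersection of saturated modules is saturated. Let $I$ be the smallest saturated module containing $I_0$, and take $q$, $b=qB'$ and $D$ from Lemmas~\ref{lma.c2} and \ref{lma.c4}. By uniqueness of division, $D$ is a module map. It remains to show that the rows of $b$ lie in the $\calO$-module generated by $I_0$. For this it suffices to prove that $D(I_0)$ generates $\calO^kq$.

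Suppose that it does not. By Zorn's lemma, $D(I_0)$ and $\calO^k(1-q)$ lie in a maximal proper submodule $M\subset\calO^k$. Put $I_1=\{c\in I:Dc\in M\}$. By step 1, this is a closed module containing $I_0$.

The module $I_1$ is saturated. Indeed, let $c=vG\in\calA_\sigma^n$, where $G$ is a system in $I_1$ and $v\in\ell^2$. Then $c\in I$, and (ii) gives $Dc=v(DG)\in\widehat M=M$.

Hence $I_1=I$, and so the rows of $DB'$ lie in $M$. But $q(DB')b=qb$, so $q(DB')=q$ by (ii). Thus $M$ contains $\calO^kq$ as well as $\calO^k(1-q)$, which is impossible.
\end{proof}

\begin{corollary}\label{cr.c5}
Let $q$ be a $k\times k$ projection over $\calO$, and let $G=qG$ be a finite matrix over $\calO$ such that $u\mapsto uG$ is injective on $\calO^kq$. Then $\norm{u}_t\leq C_t\norm{uG}_t$ on $\calA_t^kq$ for all sufficiently small $t>0$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm.c1} to the rows of $G$, and denote the resulting matrices by $q_1$ and $b_1$. Then $G=Xb_1$ and $b_1=YG$, where $X=qXq_1$ and $Y=Yq$ are matrices over $\calO$. By injectivity, $XY=q$. So $\norm{u}_t\leq C\norm{uX}_t\leq C_t\norm{uXb_1}_t$.
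\end{proof}

\section{Boundary values at thresholds}\label{sec.d}

\subsection{Reduction to finite matrices}

Let $H$ satisfy \eqref{a2}, and fix $\sigma\in(0,1/2]$ with $\norm{h}_\sigma<\infty$. Given $\delta>0$, put $\Omega=\{\lambda\in\bbR:\abs{\lambda}>\delta\}$. We split $\calN=\bbC^n\oplus\calN'$ and write $h$ as a block matrix $(h_{ij})$. We choose the splitting so that $\norm{h_{22}}_\sigma$ is small enough for the series $\sum_{j\geq1}z^{-j}h_{22}^j$ to converge in this norm when $\abs{z}>\delta/2$. If $\dim\calN<\infty$, we simply take $\calN'=0$ and $\Omega=\bbR$.

The Schur complement
$$
a(z)=h_{11}-z-h_{12}(h_{22}-z)^{-1}h_{21}
$$
is holomorphic near $\Omega$, with values in the $n\times n$ matrices over $\calA_\sigma$. For $\lambda\in\Omega$ and $\eps>0$ we have the operator relations
\begin{equation}
a(\lambda)^*=a(\lambda),\qquad a'(\lambda)\leq-1,\qquad \eps\leq-\Im a(\lambda+i\eps)\leq C\eps.
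\label{d1}
\end{equation}
Let $\Pi$ be the projection onto $\ell^2(\Gamma,\bbC^n)$. It maps $\ker(H-\lambda)$ isomorphically onto $\ker a(\lambda)$, and
\begin{equation}
a(z)^{-1}=\Pi(H-z)^{-1}\Pi=\int_\bbR\frac{d\mu(\lambda)}{\lambda-z},\qquad \mu(\cdot)=\Pi E(\cdot)\Pi .
\label{d2}
\end{equation}

Put $\nu=\tau(\mu)$. Since $\mu(\cdot)\geq0$, we have $\abs{\tau(c\mu(\cdot))}\leq\norm{c}_{\op}\nu(\cdot)\leq C_t\norm{c}_t\nu(\cdot)$. By duality,
\begin{equation}
\norm{\mu(\cdot)}_{-t}\leq C_t\nu(\cdot),\qquad t>0.
\label{d3}
\end{equation}
This is our version of \eqref{a3}. It shows that \eqref{d2} is the Cauchy transform of a Hilbert space valued measure of finite variation.

Define the set of thresholds by
$$
\calT=\Bigl\{\lambda\in\Omega:\ \limsup_{z\to\lambda,\ \Im z>0}\tau\bigl(\Im a(z)^{-1}\bigr)=\infty\Bigr\}.
$$
It is relatively closed in $\Omega$.

\begin{lemma}\label{lma.d1}
On $\Omega\setminus\calT$ the measure $\nu$ has a locally bounded density, and the spectrum of $H$ is purely a.c.
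\end{lemma}

\begin{proof}
The function $\pi^{-1}\tau(\Im a(z)^{-1})$ is the Poisson integral of $\nu$, which gives the first claim. Now let $\Lambda\subset\Omega$ be a Borel set with $\nu(\Lambda)=0$. Then $\Pi E(\Lambda)=0$. So on the range of $E(\Lambda)$ the operator $H$ coincides with $h_{22}$, whose spectrum does not meet $\Omega$. Hence $E(\Lambda)=0$.
\end{proof}

\subsection{Normalised boundary values}

\begin{lemma}\label{lma.d2}
Let $\lambda\in\calT$ and $a=a(\lambda)$. There is an $n\times n$ kernel $\varphi=\varphi^*$, with $\norm{\varphi}_{-t}<\infty$ for all $t>0$, such that:
\begin{enumerate}[\rm (i)]
\item $a\varphi=\varphi a=0$ and $\tau(a'(\lambda)\varphi)\leq-1$;
\item $[\eta,a]_f\,\varphi=0$ for every cut-off $f$ and every left translate $\eta$ of a row of $\varphi$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Choose $z_j=\lambda_j+i\eps_j\to\lambda$ so that $\Phi_j=\Im a(z_j)^{-1}\geq0$ satisfies $m_j:=\tau(\Phi_j)\to\infty$. Put $\varphi_j=\Phi_j/m_j$ and $a_j=a(\lambda_j)$. By \eqref{d2} and \eqref{d3}, $\norm{\varphi_j}_{-t}\leq C_t$ for all $t>0$. Passing to a subsequence, we may assume that $\varphi_j\to\varphi$ in all these norms. By \eqref{d1}, $\tau(a'(\lambda)\varphi_j)\leq-1$, so the same is true for $\varphi$.

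2. Put $D_j=-\Im a(z_j)$. Then $\Phi_j=a(z_j)^{-1}D_j(a(z_j)^{-1})^*$, and \eqref{d1} gives
$$
\norm{\Phi_j}^2\leq m_j/\eps_j,\qquad
\norm{a(z_j)\Phi_j}^2\leq\norm{D_j}_{\op}\,m_j\leq C\eps_jm_j .
$$
As $\norm{a_j-a(z_j)}_{\op}\leq C\eps_j$, it follows that
\begin{equation}
\norm{\varphi_j}^2\leq\frac1{\eps_jm_j},\qquad \norm{\varphi_ja_j}^2=\norm{a_j\varphi_j}^2\leq\frac{C\eps_j}{m_j}.
\label{d4}
\end{equation}
The second bound completes the proof of (i).

3. Let $\eta_j$ be the translated row of $\varphi_j$ which corresponds to $\eta$. Each entry of $[\eta_j,a_j]_f\varphi_j$, at a fixed point of $\Gamma$, has the form
$$
\langle f\eta_j,\eta_j'a_j\rangle-\langle f(\eta_ja_j),\eta_j'\rangle,
$$
where $\eta_j'$ is another translated row of $\varphi_j$. By \eqref{d4}, this is $O(1/m_j)$. On the other hand, $[\eta_j,a_j]_f\to[\eta,a]_f$ in $\calA_\sigma^n$ by Lemma~\ref{lma.b2}(i), and $\norm{\varphi_j-\varphi}_{-\sigma}\to0$. This proves (ii).
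\end{proof}

\subsection{Solutions which can be cut off}

In this subsection $0<t\leq1/4$, and $\beta$ is a finite matrix over $\calA_{2t}$ with $k$ rows such that
\begin{equation}
\norm{u}_t\leq C\norm{u\beta}_t,\qquad u\in\calA_t^k .
\label{d5}
\end{equation}

\begin{lemma}\label{lma.d3}
For each $r>0$ there exist $R>0$ and a function $\kappa\in\ell^2(\Gamma)$ with the following property. Let $\abs{x}\geq R$, let $\theta\in\calA_{-t}^k$ satisfy $\theta\beta=0$, and suppose that the restriction of $\theta$ to $\{\rho(x,\cdot)<r\}$ belongs to $\calA_t^k$. Then
$$
\abs{\theta(x)}\leq\kappa(x)e^{-t\abs{x}}\norm{\theta}_{-t}.
$$
\end{lemma}

\begin{proof}
1. Since $\Gamma$ grows at most exponentially, the embedding $\calA_t\subset\calA_{-t}$ belongs to $\Sch_{2N}$ for some integer $N$. Take $R$ with $e^{2K-R}\leq r/4$. By \eqref{b3}, there is $\omega\in\Sigma_R$ with $\rho(x,\omega)\leq r/4$.

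Fix numbers $r/2=r_0>r_1>\dots>r_{2N+1}=r/4$. For $0\leq j\leq N$, let $\phi_j$ be a cut-off which equals $1$ where $\rho(\omega,\cdot)\leq r_{2j+1}$ and equals $0$ where $\rho(\omega,\cdot)\geq r_{2j}$. Then $\phi_j\theta\in\calA_t^k$ and $\phi_N(x)=1$.

Let $\Lambda$ be a bounded left inverse of the map $u\mapsto u\beta$ in \eqref{d5}, and put $K_ju=\Lambda[u,\beta]_{\phi_j}$. By Lemma~\ref{lma.b2}(i), $K_j$ is bounded from $\calA_{-t}^k$ to $\calA_t^k$. Hence it is of class $\Sch_{2N}$ as an operator in $\calA_t^k$. Since $\theta\beta=0$, we have $\phi_j\theta=K_j\theta$. For $j\geq1$ we write this as
\begin{equation}
\phi_j\theta=K_j(\phi_{j-1}\theta)-\Lambda\Bigl(\phi_j\bigl(((1-\phi_{j-1})\theta)\beta\bigr)\Bigr).
\label{d6}
\end{equation}

2. The last term in \eqref{d6} defines a Hilbert--Schmidt operator from $\calA_{-t}^k$ to $\calA_t^k$. Indeed, if $x'$ and $x''$ lie in the supports of $1-\phi_{j-1}$ and $\phi_j$ respectively, then $(x'|x'')_o\leq C$. So $g=x'^{-1}x''$ satisfies $\abs{x'}+\abs{x''}\leq\abs{g}+2C$. By bounded overlap of shadows, each $g$ arises from $O(1+\abs{g})$ such pairs. The square of the Hilbert--Schmidt norm is therefore at most
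$$
C\sum_g(1+\abs{g})^{4s+1}e^{2t\abs{g}}\abs{\beta(g)}^2<\infty.
$$

The product $K_N\cdots K_1K_0$ is also Hilbert--Schmidt. Iterating \eqref{d6}, we find that $\phi_N\theta=S_\omega\theta$, where $S_\omega:\calA_{-t}^k\to\calA_t^k$ is a Hilbert--Schmidt operator which does not depend on $x$ or $\theta$. Let $\kappa_\omega(x)$ be the norm of the map $\theta\mapsto w_t(\abs{x})(S_\omega\theta)(x)$. Then $\kappa_\omega\in\ell^2$, and we take $\kappa=\sum_{\omega\in\Sigma_R}\kappa_\omega$.
\end{proof}

\begin{lemma}\label{lma.d4}
Let $\zeta$ be a row with $\zeta\beta=0$ and $\norm{\zeta}_{-t/2}<\infty$. Suppose that for every cut-off $f$ there is $u\in\calA_t^k$ with $(f\zeta-u)\beta=0$. Then $\zeta(o)=0$.
\end{lemma}

\begin{proof}
Let $f_y$, $y\in\Sigma_m$, be the partition of unity \eqref{b5}. Let $u_y$ be the corresponding rows, and put $\theta_y=f_y\zeta-u_y$. The row $\zeta-\sum_y\theta_y$ lies in $\calA_t^k$ and is annihilated by $\beta$. By \eqref{d5} it vanishes, so
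$$
\zeta(o)=\sum_{y\in\Sigma_m}\theta_y(o).
$$
Next, $u_y\beta=[\zeta,\beta]_{f_y}$. We use \eqref{d5}, translated to $y$, together with Lemma~\ref{lma.b2}(ii) and bounded overlap. This gives
\begin{align*}
\sum_y\norm{\theta_y}_{-t,y}^2
&\leq C\sum_y\Bigl(\norm{f_y\zeta}_{-t,y}^2+\norm{[\zeta,\beta]_{f_y}}_{t,y}^2\Bigr)\\
&\leq C\sum_xe^{-t\abs{\abs{x}-m}}\abs{\zeta(x)}^2 .
\end{align*}
Replacing $t$ by $3t/2$ in Lemma~\ref{lma.b2}(ii) only increases the commutator norms, and the terms $f_y\zeta$ carry the weight $e^{-2td(x,y)}$. So the same bound holds with $e^{-\frac32t\abs{\abs{x}-m}}$ in the last sum. Since $\norm{\zeta}_{-t/2}<\infty$, that sum is at most $Ce^{3tm/2}$.

By \eqref{b4}, $f_y(x')=0$ if $e^{-(o|x')_y}<e^{-A}$, and on this set $\theta_y=-u_y$. So for large $m$, Lemma~\ref{lma.d3} applies to the translate of $\theta_y$ by $y^{-1}$, with $x=y^{-1}$ and $r=e^{-A}$. By the Cauchy--Schwarz inequality,
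$$
\abs{\zeta(o)}\leq Ce^{-tm}\sum_y\kappa(y^{-1})\norm{\theta_y}_{-t,y}\leq C\norm{\kappa}e^{-tm/4}.
$$
It remains to let $m\to\infty$.
\end{proof}

\subsection{Factorisation at a threshold}

\begin{theorem}\label{thm.d5}
Suppose that $\lambda\in\calT$ is not an eigenvalue of $H$, and let $\varphi$ be as in Lemma~\ref{lma.d2}. Then there exist a $k\times k$ projection $q\in\calQ$ and matrices $l=lq$, $b=qb$ over $\calO$ such that
\begin{equation}
a(\lambda)=lb,\qquad \varphi l=0,\qquad b\varphi=0.
\label{d7}
\end{equation}
Moreover, for all sufficiently small $t>0$,
\begin{equation}
\norm{u}_t\leq C_t\norm{ub}_t,\qquad \norm{v}_t\leq C_t\norm{lv}_t
\label{d8}
\end{equation}
for all rows $u=uq$ and all columns $v=qv$ over $\calA_t$.
\end{theorem}

\begin{proof}
1. Apply Theorem~\ref{thm.c1} to $I_0=\{c\in\calA_\sigma^n:c\varphi=0\}$. This gives $q$ and $b$, with $b\varphi=0$ and with the first bound in \eqref{d8}. The rows of $a=a(\lambda)$ lie in $I_0$. Hence $a=lb$, where $l=lq$ has entries in $\calA_{t_0}$.

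2. Let $\beta$ be the block matrix $(b,\ 1-q)$. It satisfies \eqref{d5} with $t=t_0/2$. Let $\eta$ be a left translate of a row of $\varphi$, and put $\zeta=\eta l$. Then $\zeta\beta=0$, and $\norm{\zeta}_{-t/2}<\infty$ by \eqref{b1}.

Let $f$ be a cut-off. By Lemmas~\ref{lma.b2}(i) and \ref{lma.d2}, the row $(f\eta)a=[\eta,a]_f$ belongs to $I_0$. So $(f\eta)a=u_1b$ with $u_1=u_1q\in\calA_{t_0}^k$. The row
$$
(f\eta)l-u_1=f\zeta-\bigl(u_1-[\eta,l]_f\bigr)
$$
is annihilated by $\beta$, and $u_1-[\eta,l]_f\in\calA_{t_0}^k$. By Lemma~\ref{lma.d4}, $(\eta l)(o)=0$. As $\eta$ is an arbitrary translated row, $\varphi l=0$.

3. Now let the matrices act on columns in $\ell^2$. The operator $a$ is self-adjoint and injective, so it has dense range. Hence $b$ is injective and $l$ has dense range. By Theorem~\ref{thm.c1}(ii), the range of $b$ is dense in $q\ell^2$. Comparing von Neumann dimensions, we find first that $\tau(q)=n$, and then that $l$ is injective on $q\ell^2$. The second bound in \eqref{d8} follows from Corollary~\ref{cr.c5} with $G=l^*$.
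\end{proof}

\section{Proof of the main results}\label{sec.e}

\subsection{The linearised factorisation problem}

Fix $t\in(0,\sigma]$ and a $k\times k$ projection $q\in\calQ$ with entries in $\calA_t$. In this subsection all matrices have entries in $\calA_t$.

Let $\calX$ be the separable Hilbert space of pairs $(X,Y)$, where $X=Xq$ is $n\times k$ and $Y=qY$ is $k\times n$. Let $\calG$ be the algebra of $k\times k$ matrices $u=quq$; its unit is $q$.

Suppose that $(l,b)\in\calX$ satisfies \eqref{d8}. Then the map $\calG\ni u\mapsto(lu,-ub)\in\calX$ is bounded below. We denote the orthogonal complement of its range by $\calS$.

\begin{lemma}\label{lma.e1}
The restriction of the map $(X,Y)\mapsto Xb+lY$ to $\calS$ has a finite dimensional kernel and a closed range.
\end{lemma}

\begin{proof}
1. Call a bounded operator between spaces of columns over $\calA_t$ \emph{almost invariant} if it commutes, modulo compact operators, with right multiplication by every element of $\calA_t$. This property is preserved by sums, products, inverses and norm limits. Left multiplications are almost invariant. We claim that so are their Hilbert space adjoints.

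By density, it suffices to consider left and right translations. The adjoint of $v\mapsto v(g^{-1}\,\cdot\,)$ is $v\mapsto\phi\,v(g\,\cdot\,)$, where $\phi(x)=w_t(\abs{gx})^2/w_t(\abs{x})^2$. We need to check that $\phi(xg')-\phi(x)\to0$ as $\abs{x}\to\infty$, for each $g'$.

We have $\abs{gx}-\abs{x}=\abs{g}-2(g^{-1}|x)_o$, where $0\leq(g^{-1}|x)_o\leq\abs{g}$. Also
$$
\abs{\rho(g^{-1},x)-\rho(g^{-1},xg')}\leq\rho(x,xg')\to0.
$$
The ratio of the polynomial factors in $\phi$ tends to $1$. This proves the claim.

2. By \eqref{d8}, the operator $Tv=(lv,(1-q)v)$ is bounded below on columns of length $k$. For a column $v'$ of length $n$ put $\Lambda v'=q(T^*T)^{-1}T^*(v',0)$. Then $\Lambda(lv)=v$ if $v=qv$. By step 1, $\Lambda$ is almost invariant. We apply $\Lambda$ to matrices column by column; the map $\calK X=\Lambda(Xb)-(\Lambda X)b$ is then compact.

3. Let $W=Xb+lY$ and $u=(\Lambda X)q\in\calG$. Then
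$$
Y+ub=\Lambda W-\calK X,\qquad (X-lu)b=W-l(Y+ub).
$$
With the first bound in \eqref{d8}, this gives
$$
\norm{X-lu}_t+\norm{Y+ub}_t\leq C\bigl(\norm{W}_t+\norm{\calK X}_t\bigr).
$$
If $(X,Y)\in\calS$, the left side is at least the norm of $(X,Y)$. Since $\calK$ is compact, the lemma follows.
\end{proof}

\subsection{Countability of thresholds}

We use the following standard fact, see e.g. \cite{Chirka}. An analytic subset of a finite dimensional complex manifold is a countable union of connected complex submanifolds. Applied to the critical set of a holomorphic function, it shows that such a function has at most countably many critical values.

\begin{proof}[Proof of Theorem~\ref{thm.a1}]
1. Let us prove that $\calT$ is at most countable. Since $H$ has at most countably many eigenvalues, we may disregard them. Theorem~\ref{thm.d5} assigns to every other $\lambda\in\calT$ a projection $q\in\calQ$, a rational $t$ and a pair $(l,b)\in\calX$ satisfying \eqref{d7} and \eqref{d8}.

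There are countably many choices of $(q,t)$, so we may fix one. Let $\calE\subset\Omega\times\calX$ be the set of the corresponding triples $(\lambda,l,b)$. By separability, it suffices to show that each $(\lambda_0,l_0,b_0)\in\calE$ has a neighbourhood in $\calE$ on which $\lambda$ takes at most countably many values.

2. Let $\calS$ correspond to $(l_0,b_0)$. Consider the holomorphic map
$$
(u,X,Y)\mapsto\bigl((l_0+X)(q+u),\ (q+u)^{-1}(b_0+Y)\bigr)
$$
from a neighbourhood of zero in $\calG\times\calS$ to $\calX$; the inverse is taken in $\calG$. Its derivative at zero is an isomorphism. So every pair $(l,b)$ near $(l_0,b_0)$ can be moved to a nearby point of $(l_0,b_0)+\calS$ by a substitution $(l,b)\mapsto(lg^{-1},gb)$, with $g$ invertible in $\calG$. Such substitutions preserve \eqref{d7}.

3. Near $(\lambda_0,0,0)\in\bbC\times\calS$ define
$$
F(z,X,Y)=(l_0+X)(b_0+Y)-a(z).
$$
By Lemma~\ref{lma.e1}, the derivative of $F$ at this point has a finite dimensional kernel and a closed range. Let $\Pi_0$ be the orthogonal projection onto this range. By the implicit function theorem, $\{\Pi_0F=0\}$ is locally a finite dimensional complex manifold. The set $\{F=0\}$ is an analytic subset of it. So, locally, $\{F=0\}$ is a countable union of complex manifolds.

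4. Take a point of one of these manifolds which comes, by step 2, from a point of $\calE$. Write it as $(\lambda,l,b)$, and let $(\dot z,\dot l,\dot b)$ be a tangent vector there. Then
$$
\dot l\,b+l\,\dot b=\dot z\,a'(\lambda).
$$
We multiply by $\varphi$ and apply $\tau$; all sums converge absolutely by \eqref{b1}. By \eqref{d7},
$$
\dot z\,\tau(a'(\lambda)\varphi)=\tau(\dot l\,b\varphi)+\tau(\varphi l\,\dot b)=0 .
$$
Lemma~\ref{lma.d2}(i) gives $\dot z=0$. Thus $\lambda$ is a critical value of the holomorphic function $z$ on one of countably many complex manifolds. Hence $\calT$ is at most countable.

5. If $\dim\calN<\infty$, we take $Z=\calT$ and apply Lemma~\ref{lma.d1}. In general, let $Z$ be the complement of the largest open set on which the spectrum of $H$ is purely a.c. By Lemma~\ref{lma.d1}, the set $Z\cap\{\abs{\lambda}>\delta\}$ is at most countable for every $\delta>0$. Hence so is $Z$.
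\end{proof}

\subsection{Torsion-free groups}

For the corollaries we need one more known result.

\begin{proposition}[\cite{MY,Puschnigg}]\label{prp.e2}
If $\Gamma$ is a torsion-free hyperbolic group, then $\tau(q)$ is an integer for every projection $q$ in a matrix algebra over the reduced $C^*$-algebra of $\Gamma$.
\end{proposition}

\begin{proof}[Proof of Corollaries~\ref{cr.a2} and \ref{cr.a3}]
1. Let $\lambda\in\Omega$, and apply Theorem~\ref{thm.c1} to the rows of $a(\lambda)$. By part (i), the operators $a(\lambda)$ and $b$ have the same kernel on columns. By part (ii), the range of $b$ is dense in $q\ell^2$. Therefore
$$
\tau\bigl(E(\{\lambda\})\bigr)=n-\tau(q),
$$
and this is an integer by Proposition~\ref{prp.e2}.

2. If $\calN=\bbC$, then $\Omega=\bbR$ and this integer is $0$ or $1$. In the second case $H=\lambda$. Together with Theorem~\ref{thm.a1}, this proves Corollary~\ref{cr.a2}.

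3. The fundamental group of a closed manifold of negative curvature is torsion-free, hyperbolic and non-elementary. So Theorem~\ref{thm.a1} applies to $H=\exp(\Delta-V)$, and hence $-\Delta+V$ has no singular continuous spectrum. By step 1, $H$ has at most $\delta^{-2}\tau(H^2)=\delta^{-2}\norm{h}^2$ distinct eigenvalues in $(\delta,\infty)$. This proves Corollary~\ref{cr.a3}.
\end{proof}

\end{document}
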